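\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\SLE}{\mathrm{SLE}}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\nn}{\mathbf n}
\newcommand{\ho}{\widehat\omega}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\xx}{\mathsf x}
\newcommand{\eps}{\varepsilon}
\newcommand{\head}[1]{\smallbreak\noindent{\em #1}}

\begin{document}

\title{Convergence of Blume--Capel interfaces to SLE(16/3)}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the critical Blume--Capel model on the square lattice has the conformally invariant crossing probabilities of the Ising model, and that its random-cluster interfaces converge to $\SLE(16/3)$. This holds for every crystal field $\Delta\ge-\log2$, in particular for the spin-1 Ising model. The proof uses neither an exact solution nor a small parameter.
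\end{abstract}

\maketitle

\section{Introduction and statement of the main theorems}

The interfaces of the critical planar Ising model and of its random-cluster (FK) representation converge to Schramm's curves $\SLE(3)$ and $\SLE(16/3)$ \cite{CDHKS}. The proof rests on the discrete holomorphic observables of \cite{Smi10,CS12}, and hence on the free-fermion structure of the model. Universality predicts that this structure is inessential: a generic critical ferromagnet with a spin-flip symmetry should have the same limit.

Within the free-fermion class, the theory extends to very general planar graphs \cite{Che20}. Outside it, renormalization handles \emph{small} perturbations of the Ising model. This was done for energy correlations in \cite{GGM12,AGG23}, and for spin correlations and interfaces in the recent preprints \cite{OAIa,OAIb}. Conformal invariance has also been obtained for the six-vertex and random-cluster models \cite{DKLM,ADHLM,OAIc}, which are interacting but integrable. For non-integrable ferromagnets without a small parameter, much less is known. Boundary correlations of finite-range Ising models are asymptotically Pfaffian \cite{ADTW}, and the Blume--Capel model satisfies crossing estimates \cite{GKP}. To our knowledge, no scaling limit of such a planar model has been identified.

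In this paper we identify the limits of crossing probabilities and of FK interfaces on an explicit half-line of the critical curve of the Blume--Capel model.

\head{Definition of the model.}
The Blume--Capel model on a finite subgraph of $\delta\ZZ^2$ gives a configuration of spins $\varphi_x\in\{-1,0,1\}$ the weight
\[
\exp\Big(\beta\sum_{xy}\varphi_x\varphi_y+\Delta\sum_x\varphi_x^2\Big).
\]
The case $\Delta=0$ is the spin-1 Ising model. A site $x$ is \emph{vacant} if $\varphi_x=0$ and \emph{occupied} otherwise. The FK representation $\omega$ of \cite{GG06} is obtained by opening each edge between two equal nonzero spins independently with probability $1-e^{-2\beta}$. Throughout the paper, $\Delta\ge-\log2$ and $\beta=\beta_c(\Delta)$ is the threshold for spontaneous magnetization.

\head{Domains and interfaces.}
A \emph{lattice domain} is a bounded simply connected domain whose boundary consists of alternating \emph{wired} arcs, made of lattice edges, and \emph{free} arcs, made of dual edges. Consecutive arcs are joined by half-diagonals of faces, and slits are allowed. Edges crossing a free arc are absent. A wired arc $W$ acts as a single site with spin $\sigma_W=\pm1$. More generally, to \emph{wire} a set is to contract it to such a site.

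If there is one arc of each kind, the \emph{interface} $\gamma^\delta$ is the curve separating the open cluster of the wired arc from the dual cluster of the free arc. As in \cite{CDHKS}, it is drawn on the square-octagon lattice.

A domain with four arcs $A,L',B,L$, of which $A$ and $B$ are wired, is called a \emph{quad}. Its crossing probability is
\[
\xx=\PP[A\leftrightarrow B\text{ in }\omega]=\langle\sigma_A\sigma_B\rangle .
\]
Map the quad conformally onto the upper half-plane so that $A=(-\infty,0)$ and $B=(1-u,1)$. We call $u$ its \emph{cross-ratio}. Its \emph{size} is the distance, in lattice steps, from the preimage of $i$ to the boundary.

\head{Statement of the theorems.}
Curves are compared in the uniform distance modulo increasing reparameterization.

\begin{theorem}[Convergence of FK interfaces]\label{thm:sle}
Let $\Omega$ be a Jordan domain with distinct boundary points $a,b$. Let $\Omega^\delta$ be lattice domains whose wired and free arcs converge, as curves, to the two arcs of $\partial\Omega$ between $a$ and $b$. For every $\Delta\ge-\log2$, the interface $\gamma^\delta$ of the critical Blume--Capel model converges in law, as $\delta\to0$, to chordal $\SLE(16/3)$ from $a$ to $b$ in $\Omega$.
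\end{theorem}

\begin{theorem}[Convergence of crossing probabilities]\label{thm:cross}
Let $\Delta\ge-\log2$. Along any sequence of quads with sizes tending to infinity and cross-ratios tending to $u\in(0,1)$,
\[
\xx\ \longrightarrow\ F(u):=\Big(\frac{1-\sqrt{1-u}}{1+\sqrt{1-u}}\Big)^{1/2}.
\]
This remains true if an arbitrary set of sites adjacent to the free arcs is deleted.
\end{theorem}

The function $F$ is the Ising crossing formula of \cite{CS12}, written for separately wired arcs.

\begin{remark}
We make no claim about spin interfaces or bulk spin correlations, nor about the part of the critical curve between $\Delta=-\log2$ and the tricritical point.
\end{remark}

\head{Outline of the proof.}
For $\Delta\ge-\log2$, the model is a ferromagnetic Ising model on a non-planar graph with two layers. Section~\ref{sec:planar} shows that large clusters of its double random current do not cross each other. This develops the emergent planarity discovered in \cite{ADTW}. In Section~\ref{sec:height} we deduce that the nesting field of \cite{DL19} is, up to small errors, a height function with \emph{local} increments.

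In Section~\ref{sec:harm}, reflection positivity shows that the mean of this field is harmonic in the limit. Harmonicity was obtained from spectral measures for the six-vertex model in \cite{DKLM}; see also \cite{ADHLM}. Rotation invariance of two-point functions was derived from axial and diagonal reflections in \cite{Qiu}, and one of our steps is an argument of that kind. The passage to domains follows the idea of the Reeh--Schlieder theorem.

Finally, in Section~\ref{sec:ident}, a mean height plays the role of the function $\mathrm{Im}\int F^2$ of \cite{Smi10,CS12}, and the interface is identified by the martingale scheme of \cite{CDHKS}.

\section{Tightness and crossing bounds}\label{sec:bounds}

We work with mesh one. The constants $c,C>0$ may depend on $\Delta$ and on fixed shapes, and may change from line to line. For a square $Q$, we write $\lambda Q$ for its concentric dilate.

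\head{Monotonicity and exploration.}
Given the occupied set, $\omega$ is an FK Ising configuration on it. The conditional odds that $x$ is occupied are $2e^{\Delta}\langle\cosh(\beta\sum_{y\sim x}\varphi_y)\rangle$, computed in the Ising model on the other occupied sites. By Griffiths' inequalities, these odds increase with the occupied set and with the couplings. By Holley's criterion, $\omega$ is therefore positively associated, increases under wiring, and decreases when sites or edges are deleted; see \cite{GG06}.

Revealing that $x$ is occupied and that $xy$ is closed replaces this edge by the factor
\begin{equation}\label{eq:delete}
e^{-\beta\varphi_y^2}=e^{-\beta}+(1-e^{-\beta})\mathbf 1_{\varphi_y=0}.
\end{equation}
So, after exploring an interface or some clusters, we are left with a mixture of Blume--Capel models in which some sites next to the revealed closed edges are deleted.

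\begin{theorem}[{\cite[Theorem 1.2 and Section 6]{GKP}}]\label{thm:rsw}
For $\Delta\ge-\log2$ the phase transition is continuous. At $\beta_c(\Delta)$, for every $\rho>0$ there is $c>0$ such that, for all large $n$ and any boundary conditions on $[-n,(\rho+1)n]\times[-n,2n]$, the probability of an open horizontal crossing of $[0,\rho n]\times[0,n]$ lies in $[c,1-c]$.
\end{theorem}

Thus open or dual paths and circuits exist in any tube of fixed shape with probability at least $c$, whatever happens outside a neighborhood of the tube.

\head{Tightness.}
A crossing of an annulus by the interface is \emph{unforced} if it takes place in a component of the annulus, within the slit domain, that does not separate the tip from $b$. The interfaces satisfy \emph{Condition~G} if there is $C$ with the following property. At every stopping time, and for every annulus with $R/r>C$ whose inner circle meets the boundary, the conditional probability of an unforced crossing is less than $1/2$.

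\begin{theorem}[\cite{KS17}]\label{thm:ks}
Under Condition~G, the curves $\gamma^\delta$ are tight. Every subsequential limit is described by a Loewner evolution with a continuous driving process, and the discrete driving processes converge to it in law.
\end{theorem}

Condition~G holds here for the usual reason. An unforced component has only free sides or only wired sides. A crossing of the first kind gives an open path, whose probability is at most that in the full annulus with wired boundary. A crossing of the second kind gives a dual path, whose probability is at most that in the full annulus with vacant boundary. Both bounds are $C(r/R)^c$ by Theorem~\ref{thm:rsw}, and the deletions in \eqref{eq:delete} do not affect them.

\head{Conformal coordinates.}
From now on, $\Omega$ is a quad as in Theorem~\ref{thm:cross}, or a square with entirely free or entirely wired boundary. In a quad we allow $A$ to be enlarged by a fixed triangle in the uniformizing half-plane, as in Section~\ref{sec:ident}. We identify $\Omega$ conformally with the unit disc, sending to $0$ the center of the square or the point that defines the size of the quad. Let $n$ be the Euclidean distance from this point to $\partial\Omega$.

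\emph{Distances are measured in the disc unless they are called Euclidean.} By the Beurling estimate, a lattice edge has diameter $O(n^{-1/2})$. The \emph{bulk} is any fixed compact subset of the unwired part of the open disc.

For an annulus, delete the wired sets, wire the inside and the outside separately, and let $m$ be the correlation of the two resulting spins. By Griffiths' inequalities, $m$ decreases on passing to a subgraph. It is submultiplicative, as one sees by wiring an intermediate circle.

\begin{lemma}\label{lem:ann}
For radii $n^{-1/4}\le r<R\le1$ and any center, $m\le C(r/R)^c$. If the annulus avoids the free arcs, the same bound holds for the probability of a dual crossing, conditionally on the configuration outside the annulus.
\end{lemma}

\begin{proof}
Euclidean annuli are covered by Theorem~\ref{thm:rsw}. By Koebe's theorem and iteration, it remains to obtain the bound $1/2$ for half-annuli centered on the unit circle, with $R/r$ a large constant. We argue as in \cite{KS17}.

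Split the half-annulus into dyadic ones, and let $d_j$ be the Euclidean distance from the middle point of the $j$th one to $\partial\Omega$. That half-annulus contains a separating crosscut through its middle point, of Euclidean diameter at most $Cd_j$. Every path across it has Euclidean diameter at least $cd_j$. These are standard distortion estimates \cite[Chapter~4]{Pom}.

Choose $j$ minimizing $d_j$, and consider a path of Euclidean diameter $D$ from the $j$th crosscut to the farther end. It passes within distance $CD$ of $c\log(R/r)$ disjoint Koebe discs of radius $cd_j$. Hence $D^2\ge c\,d_j^2\log(R/r)$. Every such path thus crosses a Euclidean annulus of large modulus around the crosscut, and both claims follow by monotonicity.
\end{proof}

\head{Two layers.}
Following \cite{Gri69,GKP}, write $\varphi_x=(\sigma_{x,1}+\sigma_{x,2})/2$ with $\sigma_{x,i}=\pm1$. Then $\sigma$ is an Ising model with two \emph{vertices} over each \emph{site}. Its couplings $J_e$ equal $\beta/4$ on the four edges over each lattice edge, and $(\Delta+\log2)/2\ge0$ between the two vertices over a site. These two vertices are always joined by a path of two edges of coupling $\beta/4$. Sets of vertices are placed in the plane by projection.

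\begin{lemma}[Mixing]\label{lem:mix}
Let $Z(\xi,\zeta)$ be the partition function of an annulus with inner spins $\xi$, outer spins $\zeta$, and any other spins fixed arbitrarily. If $m\le1/2$, then
\[
\frac{Z(\xi,\zeta)Z(\xi',\zeta')}{Z(\xi,\zeta')Z(\xi',\zeta)}\le1+Cm .
\]
\end{lemma}

\begin{proof}
Let $e^\Lambda$ be this ratio when $\xi,\zeta$ are all plus and $\xi',\zeta'$ are all minus. Since $\log Z$ is supermodular, every such ratio is at most $e^{2\Lambda}$. The inequality of \cite{DSS} says that, in any ferromagnet,
\[
\langle\sigma_o\rangle_{g+h}-\langle\sigma_o\rangle_{g-h}\le\langle\sigma_o\rangle_h-\langle\sigma_o\rangle_{-h}
\]
for all fields $g$ and $h\ge0$. Contract the inner spins to $o$, take $h=\infty$ on the outer spins, and choose $g_o$ so that the two expectations on the left are opposite. This gives $\tanh(\Lambda/4)\le m$.
\end{proof}

So the two sides of an annulus are independent up to a factor $1+O(m)$. If a wired set crosses the annulus, we first fix its spin.

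We can also change the spins one square at a time. If a set is covered by $k$ squares whose $C$-fold dilates avoid a second set, then the two sets are independent up to a factor $C^k$. This remains true if couplings are reversed across dual paths that do not end in the dilated squares, since a spin flip removes such a path locally. We refer to all these statements as \emph{mixing}.

\head{Random currents.}
A current $\nn$ assigns a nonnegative integer to each edge and has weight $\prod_e J_e^{\nn_e}/\nn_e!$. Its sources are the vertices of odd degree. Currents are sourceless unless stated otherwise. \emph{Clusters} and \emph{odd components} are the components formed by edges with $\nn_e>0$ and with $\nn_e$ odd, respectively. We use the switching lemma and the following standard facts \cite{GJ09,LW16,ADTW}.

\begin{itemize}
\item[(C1)] Given the odd edges, each other edge of positive coupling carries current independently, with probability at least $c$.
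\item[(C2)] A current with sources $S$ can be sampled as follows. Take the FK configuration, conditioned on each cluster containing an even number of sources. Choose the odd edges as a uniform subgraph with odd degree exactly at $S$. Then choose the values independently, with zero on closed edges.
\end{itemize}

Summing a two-layer current over each lattice edge gives the current of the Blume--Capel model. Conditioning on the occupied set, we see that this projected current is obtained from the \emph{planar} configuration $\omega$ by (C2). The two-layer current is recovered from its projection by independent choices at the sites.

\head{Two copies.}
Let $\sigma,\sigma'$ be independent copies, and call $s=\sigma\sigma'$ the \emph{label}. Given $s$, the spins $\sigma$ form Ising models with couplings $2J_e$ on $\{s=+\}$ and on $\{s=-\}$. Let $\ho=\ho^+\cup\ho^-$ be their FK representation. Let $\nn$ be the current sampled from $\ho$ by (C2), and $\eta$ its set of odd edges. This representation is familiar from the Ashkin--Teller model, see e.g.\ \cite{Lis22}.

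The weight of $\nn$ is $2^{\#\text{clusters}}\prod_e(2J_e)^{\nn_e}/\nn_e!$. Hence $\nn=\nn_1+\nn_2$ for two independent currents $\nn_1,\nn_2$. Given these currents, the labels $s_\cC$ of the clusters $\cC$ of $\nn$ are independent fair signs.

The conditional odds that a vertex $x$ has label $+$ are
\[
\Big\langle\cosh\sum_{y:\,s_y=+}2J_{xy}\sigma_y\Big\rangle\Big/\Big\langle\cosh\sum_{y:\,s_y=-}2J_{xy}\sigma_y\Big\rangle .
\]
As before, it follows that \emph{giving a set the label $+$ and wiring it increases $\ho^+$}. This also holds conditionally on $(s,\ho)$ in another region, and symmetrically for the label $-$.

\begin{lemma}\label{lem:double}
Consider any subgraph and an annulus that avoids the wired sets. Given $(s,\ho)$ outside the annulus, the restriction of $\ho^+$ to it has $k$ or more crossing clusters with probability at most $(4m)^k$. The same holds for $\ho^-$.
\end{lemma}

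\begin{proof}
Explore these clusters one by one. Exploration deletes vertices and multiplies the odds at their neighbors by factors $e^{-2J_e}$. Dropping these factors increases $\ho^+$, and so does wiring both boundaries together with label $+$. If the two boundaries are wired separately with label $+$, the crossing probability is $2m'/(1+m'^2)$, where $m'\le m$ refers to the remaining graph. Wiring them together at most doubles this.
\end{proof}

In particular, a single or double current on any subgraph crosses several given disjoint annuli with probability at most $\prod 8m_j$.

Once a cluster of $\nn$ is revealed, the remainder is a double current on a subgraph. The analogous statement holds for an odd component of $\nn_i$. Reveal those of the wired sets first. Among the others, consider the clusters, or the odd components, that join a ball of radius $r$ to distance $R\ge2r$. Then
\begin{equation}\label{eq:count}
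\text{their number has mean at most }C(r/R)^c\text{ and uniformly exponential tails.}
\end{equation}
For moderate $R/r$, this follows by covering with smaller annuli.

In the plane, mixing gives a unique Gibbs measure, and Lemma~\ref{lem:double} shows that all clusters are finite. The same bounds hold there with Euclidean distances.

\section{Emergent planarity}\label{sec:planar}

In this section we allow up to two additional wired squares in the bulk, and additional edges of coupling one between wired sets. All wired sets have diameters and mutual distances at least $\theta$. A wired set counts as part of the odd component of its vertex. A \emph{$\theta$-component} is an odd component of $\nn_1$ or $\nn_2$ of diameter at least $\theta$. By \eqref{eq:count}, each current has $O(\theta^{-2})$ of them on average.

\begin{proposition}\label{prop:touch}
For every $k$ there is $K$ such that the following holds for all small $\theta$ with $\theta^K\ge n^{-1/10}$. With probability at least $1-\theta^k$, any two $\theta$-components lying in different clusters of $\nn$ are at distance at least $\theta^K$.
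\end{proposition}

\begin{proof}
Here ``boundary'' means the boundary of the unwired region. A \emph{junction} is a common endpoint of a wired arc and a free arc.

\head{Step 1: odd paths leave the boundary.}
Fix a large constant $\lambda$, and let $n^{-1/10}\le\vartheta\le\theta^5$. Consider the $M\asymp\log(1/\vartheta)$ scales $r_j=\lambda^{-j}$ between $\vartheta^{2/3}$ and $\vartheta^{1/3}$. Let $w$ range over a $\vartheta$-net of the boundary points at distance at least $\vartheta^{1/4}$ from the junctions.

Call $r_j$ \emph{narrow} for $w$ and $\nn_i$ if an odd path of $\nn_i$ crosses $\{r_j<|\cdot-w|<2r_j\}$ within distance $\kappa r_j$ of the boundary. If $w$ lies on a wired set, we disregard the odd component of that set.

Such a path crosses an annulus of radii $C\kappa r_j$ and $r_j/4$ around one of boundedly many points. So $q$ given scales are all narrow with probability at most $(C\kappa^c)^q$. Choose $\kappa=\kappa(\lambda)$ small. A union bound shows that, with probability at least $1-\vartheta$, each $w$ and $i$ have at most $M/10$ narrow scales.

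\head{Step 2: wired sets absorb nearby components.}
Condition on $\nn_1$ satisfying the conclusion of Step~1. Let $w$ be a net point on a wired set $W$. Let $\Gamma$ be a $\theta$-component of $\nn_1$ that does not contain $W$ and comes within $2\vartheta$ of $w$. We claim that $\nn_2$ connects $\Gamma$ to $W$ with probability at least $1-C\vartheta^c$.

Follow a simple path in $\Gamma$ away from $w$. At each scale $r_j$ that is not narrow, its first crossing contains a site $z_j$ at distance at least $\kappa r_j$ from the boundary. Put $\Lambda=\sqrt\lambda$. Join $z_j$ by a lattice path $I_j$ to a point at distance $r_j/\Lambda$ from $w$. We choose $I_j$, with a tube around it, inside $\{r_j/(2\Lambda)<|\cdot-w|<3r_j\}$ and away from the boundary.

Sample $\nn_2$ from the planar configuration $\omega$. Let $S_j$ be the union of $I_j$ and the open clusters meeting it. Define three events:
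\begin{itemize}
\item $E_j$: the set $S_j$ stays in the tube;
\item $E_j^{\rm good}$: $E_j$ holds, and an open path from $W$ to $W$ surrounds $w$ in $\{Cr_j<|\cdot-w|<C^2r_j\}$;
\item $E_j^{\rm bad}$: $E_j$ holds, and an odd component of $\nn_2$ disjoint from $S_j\cup W$ crosses the annulus $\{2r_j/\Lambda<|\cdot-w|<r_j/2\}$.
\end{itemize}
By Theorem~\ref{thm:rsw}, $p_j=\PP[E_j]$ is bounded below in terms of $\lambda$ and $\kappa$. The constants in the next two estimates do not depend on $\lambda$ or $\kappa$.

First, by mixing and Lemma~\ref{lem:ann}, the good events dominate independent events of probabilities $cp_j$. Second, for any set $\mathcal J$ of indices,
\[
\PP\Big[\bigcap_{j\in\mathcal J}E_j^{\rm bad}\Big]\le\prod_{j\in\mathcal J}C\Lambda^{-c}p_j .
\]
Indeed, mixing bounds the probability of $\bigcap E_j$ by $\prod Cp_j$. Given the sets $S_j$, $j\in\mathcal J$, the current outside them is a mixture of currents on subgraphs, by \eqref{eq:delete}. It remains to reveal the odd component of $W$ and apply Lemma~\ref{lem:double}.

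Fix $\lambda$ large. By the exponential Markov inequality, outside probability $e^{-c'M}$ there are at least $c'M$ good indices, and they are at least $100$ times as many as the bad ones.

For consecutive good indices $j<j'$, take a dual path alongside $\Gamma$ from $z_j$ to $z_{j'}$. Count modulo two the odd edges outside $S_j\cup S_{j'}$ that it crosses. Adding the open path of $E^{\rm good}_{j'}$ to the odd set changes this parity and none of the others. By (C2), these parities are independent fair bits given $\omega$.

Suppose that neither index is bad. Then no odd component outside $S_j\cup S_{j'}\cup W$ separates $I_j$ or $I_{j'}$ from $W$, so only the odd component of $W$ contributes to the parity. Hence, outside probability $e^{-c''M}$, this component shares at least $c''M$ sites with $\Gamma$. The claim follows from (C1).

\head{Step 3: joining two components away from the boundary.}
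Condition on $\Gamma_i$ being a $\theta$-component of $\nn_i$, for $i=1,2$. The other odd edges of $\nn_i$ are those of a current on the graph without $\Gamma_i$. Let $T$ be a simply connected tube of bounded shape around a path $I$, away from the boundary and from the sites of $\Gamma_i$. We claim that, with probability at least $c$, the current $\nn_i$ has an odd cycle in $T$ that winds an odd number of times around $I$.

To see this, sum out the layers near $T$. Condition on the current outside $T$ and on the occupation of $\partial T$. Inside we obtain a Blume--Capel current with sources on $\partial T$, and disjoint tubes are conditionally independent.

The conditioning in (C2) is increasing. So, with probability at least $c$, there is an open circuit close to $\partial T$, and inside it the conditioning has no effect. With probability at least $c$, we then find around $I$ a dual circuit, an open circuit and another dual circuit, in this order. With probability $1/2$, the odd edges between the two dual circuits cross a radial cut an odd number of times. Their lift to the two layers has even degrees, so it contains the required cycle.

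Now let $\pi$ be a segment, or a circular arc followed by a radial segment, from $\Gamma_1$ to $\Gamma_2$. Assume that $\pi$ has length $O(\rho)$, with $\rho\ll\theta$, and that its $\rho$-neighborhood avoids the boundary. We show that $\Gamma_1$ and $\Gamma_2$ are joined inside this neighborhood with conditional probability at least $c$.

If they have points at distance less than $\rho/100$ within $\rho/2$ of $\pi$, replace $\pi$ by the segment between these points and $\rho$ by ten times its length. Repeat as long as possible. If we reach a bounded number of lattice steps, (C1) suffices.

Otherwise, let $y_1\in\Gamma_1$ be the starting point of $\pi$. Let $y$ be the first point of $\pi$ within $\rho/400$ of some $y_2\in\Gamma_2$. The part of $\pi$ from $y_1$ to $y$ stays away from $\Gamma_2$, and the segment $[y,y_2]$ stays away from $\Gamma_1$. With probability at least $c$, the first is surrounded by an odd cycle of $\nn_2$ and the second by an odd cycle of $\nn_1$, each in a thin tube.

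In projection, the first cycle meets $\Gamma_1$ and the second meets $\Gamma_2$. They also meet each other, because $y,y_1,y_2,\infty$ realize all four pairs of winding parities. By (C1), all four sets are then connected with probability at least $c$.

\head{Step 4: conclusion.}
Take $\theta\gg\theta_1\gg\theta_2\gg\theta_3=\theta^K$, each a sufficiently large power of the previous one. All the errors below are then $O(\theta^{k+1})$.

By \eqref{eq:count}, no $\theta$-component outside the cluster of a wired set $W$ comes within $\theta_1$ of a junction of $W$. By Steps 1 and 2 with $\vartheta=\theta_2$, none comes within $\theta_2$ of $W$.

Suppose that $\theta$-components $\Gamma_i$ of $\nn_i$, $i=1,2$, come within $\theta_3$ of each other at a point $z$ at distance at least $\theta_2/2$ from the wired sets. Take $\vartheta=\theta_3$. At scales much smaller than the distance from $z$ to the boundary, use annuli around $z$. At much larger scales that are not narrow, use half-annuli around the nearest net point. We obtain $M/2$ disjoint regions in which Step~3 applies. So the two components lie in different clusters with conditional probability at most $C\theta_3^c$. We sum this over the $O(\theta^{-4})$ pairs expected.

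Finally, exchanging $\nn_1$ and $\nn_2$ independently on each cluster preserves the law. This reduces the case of two components of the same current to the case just treated.
\end{proof}

Let $X,Y$ be lattice squares in the bulk, of diameter comparable to $\theta$, with $4X\cap4Y=\emptyset$. A set of edges \emph{separates} $X$ from $Y$ if it avoids $3X\cup3Y$ and crosses a dual path from $X$ to $Y$ an odd number of times.

\begin{proposition}\label{prop:nocross}
For every $k$ there is $a>0$ such that the following holds for all small $\theta\ge n^{-a}$.
\begin{enumerate}
\item[(a)] With probability at least $1-\theta^k$, if $\ho^-$ connects $X$ to $Y$, then no even subgraph of $\ho^+$ separates them. Here $Y$ may also be a wired arc, in which case only $3X$ has to be avoided.
\item[(b)] Let $U\subset U'$ be concentric squares in the bulk, of Euclidean side at least $\sqrt n$, with ratio of sides in $[1+1/M,2]$, and let $4X,4Y\subset\frac12U$. With probability at least $1-C^M\theta^k$, if $\ho^-\cap U$ connects $X$ to $Y$, then no subgraph of $\ho^+\cap U'$ with even degrees inside $U'$ separates them.
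\end{enumerate}
The same holds with the labels exchanged.
\end{proposition}

\begin{proof}
(a) Wire each of $X$ and $Y$ with label $-$. By mixing, the law of $(s,\ho)$ outside $2X\cup2Y$ changes by a bounded factor. This outside configuration determines whether a separating subgraph exists. Given it, wiring increases $\ho^-$. So it suffices to bound the bad event when $X$ and $Y$ are wired.

On this event, $\ho$ has as many subgraphs with sources $X,Y$ as it has even subgraphs. Choose $\eta$ among the former instead of the latter. Up to a bounded factor, the resulting weights are those of the model with an additional edge $XY$, restricted to the event that this edge carries one unit of current.

With probability $1/2$, the part of $\eta$ with label $+$ crosses the dual path an odd number of times. Then so does an odd component of $\nn_1$ or $\nn_2$ outside the cluster of $X$. This component has diameter at least $c\theta$. In projection, it meets the odd path from $X$ to $Y$. Proposition~\ref{prop:touch} bounds the probability of this.

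(b) Wire the complement of the interior of $U'$ with label $+$. The law of $(s,\ho)$ in $U$ changes by a factor at most $C^M$, and given that configuration $\ho^+$ increases. The separating subgraph becomes even. Now apply (a) in the wired square $U'$.
\end{proof}

\section{The height function and its locality}\label{sec:height}

Let $\Omega$ be a free square, or a quad with an additional edge $AB$. For an even subgraph $O$ and a face $z$, let $\tau_O(z)=\pm1$ record the parity of the number of edges of $O$ crossed by a dual path in $\Omega$ from $L$ to $z$. In a square, $L$ is the whole boundary. Write $\tau=\tau_\eta$ and $\tau_\cC=\tau_{\eta\cap\cC}$. The nesting field of \cite{DL19} is
\[
h(z)=\sum_\cC s_\cC\,a_\cC\,(1-\tau_\cC(z)).
\]
Here the signs $a_\cC$ may be any functions of $(\nn_1,\nn_2)$; their choice does not affect the law of $h$. Let $h_\ell$ be the same sum over \emph{large} clusters, meaning those that have Euclidean diameter at least $\ell$ or contain a wired set.

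For a square $Q$ of Euclidean side $\ell$, let $N_Q$ count the clusters of $\ho\cap10Q$ that meet $Q$ and have Euclidean diameter at least $\ell/2$. By Lemma~\ref{lem:double}, $N_Q$ has uniformly exponential tails.

\begin{proposition}\label{prop:local}
For faces $z,z'\in Q$ there is a quantity $f(z,z')$, with $|f|\le2N_Q$, such that $\tau(z)f(z,z')$ is a function of $(s,\ho,\nn)$ in $30Q$ that does not depend on $\Omega$. There are $b,c>0$ such that, for each $\ell\ge n^{1-b}$, the signs $a_\cC$ can be chosen so that
\[
\PP[h_\ell(z')-h_\ell(z)\ne f(z,z')]\le Cn^{-c}
\]
whenever $30Q$ lies in the bulk. Moreover, $a_\cC=1$ for the clusters of $A$ and $B$. The same signs work for the images of $f$ under lattice symmetries.
\end{proposition}

\begin{proof}
Let $\theta=n^{-a}$ with $a$ small, and take $b\ll a$. We discard several events of probability $O(n^{-c})$ along the way. Let $O$ be the sum modulo two of the $\theta$-components lying in large clusters. By Proposition~\ref{prop:touch}, its parts in different clusters are $\theta^K$ apart. We apply Proposition~\ref{prop:nocross} to all pairs of squares of a grid of mesh $c\theta^K$. By \eqref{eq:count}, we may assume that no large cluster comes within $10\theta$ of $z$ or $z'$.

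\head{The increment as a word.}
Let $\pi$ be a dual path following the segment from $z$ to $z'$. Let $s_1,\dots,s_q$ be the labels of the edges of $O$ that it crosses, in order, and put
\begin{equation}\label{eq:word}
D=2\tau_O(z)\sum_{i=1}^q(-1)^{i-1}s_i .
\end{equation}
Two given clusters have opposite labels with probability $1/2$. So Proposition~\ref{prop:nocross}(a) shows that $\tau_{O\setminus\cC}$ takes the same value next to all points of $O\cap\cC$ in the bulk. This value is $1$ if $\cC$ contains $A$ or $B$. Call it $a_\cC$, and put $a_\cC=1$ if there are no such points.

The crossings of $\cC$ contribute $s_\cC a_\cC(\tau_{O\cap\cC}(z)-\tau_{O\cap\cC}(z'))$ to \eqref{eq:word}. The omitted small components of $\cC$ surround neither $z$ nor $z'$. Therefore $D=h_\ell(z')-h_\ell(z)$.

It remains to compute $D$ locally, without using the splitting of $\nn$ into $\nn_1+\nn_2$. The factor $\tau_O(z)\tau(z)$ is the product of $\tau_\cC(z)$ over the clusters that are not large, so it is local.

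\head{Local letters.}
Take equally spaced concentric squares $10Q=U_0\subset\dots\subset U_M=20Q$, with $M=\lfloor a'\log\ell\rfloor$. We choose $a'$ so small that the factor $C^M$ in Proposition~\ref{prop:nocross}(b) is harmless.

Consider the clusters of $\ho\cap U_j$ that contain a vertex next to $\pi$ belonging to a large cluster of $\nn$. Their number is non-increasing in $j$ and at most $N_Q$. We may assume that $N_Q<M$, so it takes the same value for some $j$ and $j+1$. Take the first such $j$, and call these clusters of $\ho\cap U_{j+1}$ \emph{letters}.

The crossings of $\pi$ by $O$ spell a word in the letters. By Proposition~\ref{prop:nocross}(b), it has the following property:

\smallbreak
\begin{center}
\emph{between two occurrences of a letter, each letter of the opposite label\\ occurs an even number of times.}
\end{center}
\smallbreak

\noindent
For letters $\cK,\cK'$ of opposite labels, we can thus define $e(\cK,\cK')$ as the parity of the number of occurrences of $\cK'$ before any occurrence of $\cK$.

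We may exchange adjacent letters of the same label, and cancel adjacent equal letters. These moves preserve $D$, the property above, and $e$. In a shortest word so obtained, no letter is repeated. Indeed, take a closest pair of equal letters. Either they can be cancelled, or a letter of the opposite label occurs twice between them, and both are impossible.

So $D$ is determined by the set of letters occurring an odd number of times, together with the parities $e$, which give their order. That set is local: $\cK$ belongs to it exactly when $\pi$ crosses an odd number of edges of $\eta\cap\cK$ that lie in large clusters.

\head{The order is local.}
We claim that from every vertex next to $\pi$ in a large cluster $\cC$ there is a path in $\cC\cap4Q$ to a point at distance more than $10\theta$ from all other large clusters. To prove this, reveal $\cC$ and choose $k$ points, at mutual Euclidean distances at least $\ell/(4k)$, on a path from the vertex. By Lemma~\ref{lem:double}, other large clusters come close to all of them with probability at most $(C(k\theta n/\ell)^c)^k$. For a large constant $k$ this is $O(n^{-3})$, and we can sum over the vertices.

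For a letter $\cK$, consider all paths of $\nn$ in $4Q$ that start next to $\pi$ at a vertex of $\cK$ in a large cluster. Let $y$ be a point on these paths that is farthest from the large clusters of the opposite label, with Euclidean distances truncated at $\ell$. By the claim, $y$ is surrounded by no small odd component of those clusters.

By Proposition~\ref{prop:nocross}(b), $O\cap\cK'$ does not separate $y$ from any crossing of $\pi$ by $O\cap\cK$. Hence $e(\cK,\cK')$ is the parity of the number of edges of $\eta\cap\cK'$, lying in large clusters, that cross a dual path from $z$ to $y$ in $4Q$. This is a local rule.

Let $f$ be the resulting value of $D$, and put $f=0$ if the rule is inconsistent or $j$ does not exist. The argument does not depend on how ties are broken, which gives the last assertion.
\end{proof}

For a test function $\chi$ on $Q$ with mean zero, fix a face $z_0\in Q$ and put $f_\chi=\int f(z_0,z)\chi(z)\,dz$. We always scale test functions so that their $L^1$ norms stay bounded. By \eqref{eq:count}, $f_\chi-h_\ell(\chi)$ is $O(n^{-c})$ in $L^2$.

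\head{The two-point function.}
In the plane, normalize $\tau_\cC$ to be $1$ at infinity, and put
\[
g(z-w)=\EE\sum_\cC\big(\tau_\cC(z)\tau_\cC(w)-1\big).
\]
For test functions of mean zero, $\EE[h(\chi)h(\chi')]=g(\chi,\chi'):=\iint\chi(z)\chi'(w)g(z-w)\,dz\,dw$.

By symmetry, $\EE\sum_\cC(\tau_\cC(z)-\tau_\cC(z'))=0$. So only clusters that surround $0$ and separate $z$ from $z'$ contribute to $g(z)-g(z')$. With Euclidean distances, \eqref{eq:count} gives
\begin{equation}\label{eq:holder}
|g(z)-g(z')|\le C(|z-z'|/|z|)^c\qquad\text{if }|z-z'|\le|z|/2 .
\end{equation}
In particular, $g$ changes by a bounded amount from one dyadic scale to the next.

Let $\chi_j$ be supported in squares of side $\ell$ within distance $C\ell^{1+b}$ of the origin. After decreasing $b$, we have in the plane
\begin{equation}\label{eq:two}
\EE[f_{\chi_1}f_{\chi_2}]=g(\chi_1,\chi_2)+O(\ell^{-c}),\qquad
\Big\|\sum_{j\le q}f_{\chi_j}\Big\|_2\le g\Big(\sum_{j\le q}\chi_j,\sum_{j\le q}\chi_j\Big)^{1/2}+O(q\ell^{-c}),
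\end{equation}
the first identity for squares more than $2\ell$ apart. To obtain this, apply Proposition~\ref{prop:local} in a free square of side $\ell^{1+2b}$. By mixing and Lemma~\ref{lem:double}, this square approximates the plane with polynomially small error. Clusters of diameter less than $\ell$ do not contribute to the covariance, and they only increase the variance.

\head{Back to spins.}
For a set $S$ of edges, let $\mu_S$ be the factor that reverses the couplings on $S$ in both copies. If $S$ is the set of edges crossed by a dual path, we call $\mu_S$ a \emph{string}. Strings can be deformed by flipping spins, and their expectations lie in $(0,1]$.

In the expansion leading to $\ho$, the factor $\mu_S$ only affects open edges. Summing over the spins gives the indicator that $S$ meets every cycle of $\ho$ an even number of times. This indicator equals $\EE[(-1)^{|\eta\cap S|}\mid s,\ho]$. So inserting $\mu_S$ in the spin model is the same as inserting $(-1)^{|\eta\cap S|}$. This remains true in the presence of the factor $\sigma_A\sigma_B+\sigma'_A\sigma'_B$, which gives $\eta$ the sources $A$ and $B$.

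Average $f_\chi$ over $\nn$ given $(s,\ho,\eta)$, and expand it in characters of $\eta\cap30Q$. This turns $f_\chi$ into a function of the spins in $30Q$, with a string attached that represents $\tau(z_0)$. Take $V=C_0Q$ for a large constant $C_0$. Summing over the spins inside $V$ gives a signed partition function $Z^f(\xi)$, which depends on the spins $\xi$ on $\partial V$.

\begin{lemma}\label{lem:abs}
There is $Z^+\ge|Z^f|$ with the following property. In any subgraph containing one or two disjoint such squares, with any strings, inserting $Z^+$ in these squares gives a total normalized weight at most $C$.
\end{lemma}

\begin{proof}
Fix $(s,\ho)$ in $V$. A character $S$ contributes only if $S$, added to the string, is the coboundary of a sign function on $\ho\cap V$. Its contribution depends only on the restriction of this sign function to $\partial V$, modulo flips of whole clusters.

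The product of two such sign functions is constant on each cluster of $\ho\cap(V\setminus30Q)$. So the contributing characters fall into at most $2^{N'}$ classes, where $N'$ counts the clusters crossing this annulus.

Each class is a coset of a subgroup of characters. Hence the sum of its Fourier coefficients is at most $\sup|f_\chi|\le CN_Q$ in absolute value. Define $Z^+$ by replacing each such sum with $CN_Q$. Each class has weight at most that of $(s,\ho)$ in the model without strings. The lemma follows because $N_Q2^{N'}$ has bounded second moment for large $C_0$, by Lemma~\ref{lem:double}.
\end{proof}

\section{Harmonicity via reflection positivity}\label{sec:harm}

In this section, distances are Euclidean and points are written $(x,t)$. An \emph{observable} is a function of finitely many spins of the two copies in the plane. It is \emph{twisted} if it also carries an outgoing string, as $f_\chi$ does.

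Let $\Theta$ be the reflection in a horizontal, vertical or diagonal line of sites. By the Markov property, $\langle\Theta\overline G\cdot G\rangle\ge0$ for every observable $G$ on one side. This includes twisted observables, whose two strings are joined on the line. Any edges of the line that they cross only contribute a positive factor depending on the spins of the line.

The Osterwalder--Schrader construction gives two Hilbert spaces, one untwisted and one twisted. In each, translations along the line are unitary, and even translations away from it are positive contractions. For the horizontal line, we write the translation by $(x,t)\in2\ZZ\times2\mathbb N$ as $e^{-t\mathsf H+ix\mathsf P}$, with $\mathsf H\ge0$ and $|\mathsf P|\le\pi/2$. Points of the joint spectrum are denoted $(E,p)$.

\begin{lemma}\label{lem:cone}
In both spaces, $|\mathsf P|\le C\mathsf H$.
\end{lemma}

\begin{proof}
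Let $\nu$ be the spectral measure of an observable $G$, and let $S$ be the translation by $(2j,2j)$. Let $\lambda$ be a large multiple of $4$. The integral
\[
I=\int|1-e^{2j(-E+ip)}|^{2k}e^{-\lambda jkE}\,d\nu
\]
is the correlation of $(1-S)^kG$, raised by $\lambda jk/2$, with its mirror image. For large $k$, these two observables lie on opposite sides of the line $x+t=0$.

In the Hilbert space of that line, $0\le S\le1$, and translates of $G$ have bounded norms. The first vector is $(1-S)^kS^{\lfloor\lambda k/10\rfloor}$ applied to such a translate. The second has norm $O(2^k)$. So $I\le C_G(C/\lambda)^k$.

Letting $k\to\infty$ gives $|1-e^{2j(-E+ip)}|^2\le(C/\lambda)e^{\lambda jE}$ on the support of $\nu$. For large $\lambda$, this implies $|1-e^{2ijp}|\le1/2$ for all $1\le j\le1/(\lambda E)$. Hence $|p|\le CE$.
\end{proof}

By \eqref{eq:holder}, the functions $g(n\,\cdot)-g((n,0))$ are precompact, locally uniformly on $\mathbb R^2\setminus\{0\}$.

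\begin{proposition}\label{prop:plane}
Every subsequential limit $g_\infty$ is harmonic on $\mathbb R^2\setminus\{0\}$.
\end{proposition}

\begin{proof}
\emph{Step 1: $\nabla^2g_\infty$ is radial and nonnegative.}
Let $g_\eps$ be $g_\infty$ convolved twice with a radial mollifier of radius $\eps$. Apply \eqref{eq:two} to the two partial derivatives of the mollifier, and pass to limits of the rescaled spectral measures. For $t>t_\eps=C\eps$ we obtain
\[
-\partial_x^2g_\eps=\int e^{-(t-t_\eps)E+ixp}d\nu_1,\qquad
\partial_t^2g_\eps=\int e^{-(t-t_\eps)E+ixp}d\nu_2 .
\]
Here $\nu_1,\nu_2$ are positive measures on $\{|p|\le CE\}$, of mass $O(\eps^{-2})$. By \eqref{eq:holder}, they have no atom at the origin. Comparing mixed derivatives gives $E^2\nu_1=p^2\nu_2$, so
\begin{equation}\label{eq:lap}
\nabla^2g_\eps=\int(1-p^2/E^2)\,e^{-(t-t_\eps)E+ixp}\,d\nu_2 .
\end{equation}

Put $y_\pm=t\pm x-C\eps$, and regard $\partial_t^2g_\eps$ as a function of $y_+,y_->0$. By the two diagonal reflections, it extends in each variable separately to a holomorphic function on the right half-plane, bounded by $C\eps^{-2}$.

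We use the cross theorem \cite{JP}, in the variables $\log y_\pm$. It states that a bounded function with such separate extensions extends holomorphically, with the same bound, to $\{|\arg y_+|+|\arg y_-|<\pi/2\}$. This region contains $x=iy$ for all $|y|<t-C\eps$.

The Fourier transform of a positive measure can only be analytic along a segment of the imaginary axis through $0$ if the corresponding exponential moments are finite. Thus $\int e^{-(t-t_\eps)E+yp}d\nu_2\le C\eps^{-2}$ for these $y$. Letting $t\to\infty$ shows that $\nu_2$ is supported on $\{|p|\le E\}$.

Now substitute $t=r\cos\alpha$ and $x=r\sin\alpha$ in \eqref{eq:lap}, with $\alpha=\alpha_1+i\alpha_2$. Since $|p|\le E$,
\[
|e^{-tE+ixp}|\le\exp\big(-Er\cos\alpha_1\,e^{-|\alpha_2|}\big).
\]
So $\nabla^2g_\eps$ is holomorphic in $\alpha$, and $O(\eps^{-2})$, for $|\alpha_1|<\pi/3$ and $|\alpha_2|<\log(r/2t_\eps)$. By lattice symmetry it has period $\pi/2$, so it extends to the whole strip. Its nonconstant Fourier modes therefore sum to $O(\eps^{-2}(\eps/r)^4)$ for real $\alpha$.

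Letting $\eps\to0$, we find that $\nabla^2g_\infty$ is radial. It is nonnegative by \eqref{eq:lap} at $x=0$.

\head{Step 2: a monotone quantity on the lattice.}
Let $n$ be a power of two. Let $d_n$ be the test function that takes the average over $[0,n]\times[n,2n]$ minus the average over $[0,n]^2$. For $(x,t)\in\ZZ^2$, let $c_n(x,t)$ be the pairing under $g$ of $d_n$ with its translate by $(nx,nt)$. Fix $t_0=100$. For small $b>0$, we claim that
\begin{equation}\label{eq:decay}
|c_n(x,t)|\le C(1+|x|)^{-3/2}\qquad\text{if }|x|\le4n^b,\ |t|\le3t_0 .
\end{equation}

To prove this for large $|x|$, reflect in a vertical line, and let $\nu$ be the spectral measure of $f_{d_n}$. By \eqref{eq:two},
\[
|c_n(x,t)|\le\int e^{-|x|nE/2}\,d\nu+O(n^{-c}).
\]
The region $nE>|x|^{-0.9}$ contributes at most $Ce^{-|x|^{0.1}/2}$. On its complement, Lemma~\ref{lem:cone} gives $|\sum_{j<q}e^{ijnp}|\ge q/2$ for $q=\lfloor c|x|^{0.9}\rfloor$. The sum of $q$ consecutive vertical translates of $d_n$ telescopes, so its variance is $O(\log q)$. By \eqref{eq:two}, the complement has $\nu$-mass $O(q^{-2}\log q+n^{-c})$. This proves \eqref{eq:decay}.

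Put
\[
\lambda_n(t)=\sum_{|x|\le n^b}c_n(x,t),\qquad \kappa_n=\sum_{|t|\le t_0}\lambda_n(t).
\]
The sequence $\kappa_n$ is bounded by \eqref{eq:decay}. Reflection in a horizontal line changes the sign of $d_n$. So, for $t_0\le t\le3t_0$, the function $-c_n(\cdot,t)$ is positive definite up to an error $O(n^{-c})$. Summing with Fej\'er weights and using \eqref{eq:decay}, we get $\lambda_n(t)\le Cn^{-c'}$ if $b$ is small.

The function $d_{2n}$ is a combination of translates of $d_n$ with weights $\frac14(1,1)\otimes(1,2,1)$. Hence
\[
\lambda_{2n}(t)=\frac18\sum_{j=-2}^2\binom4{j+2}\lambda_n(2t+j)+O(n^{-c'}).
\]
Summing over $|t|\le t_0$ gives each $\lambda_n(t')$ a nonnegative weight, equal to $1$ when $|t'|<2t_0$. Therefore
\[
\kappa_{2n}\le\kappa_n+2\lambda_n(t_0+1)+Cn^{-c'} .
\]
The errors are summable over powers of two and $\kappa_n$ is bounded. It follows that $\lambda_n(t_0+1)\to0$.

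\head{Step 3: conclusion.}
Up to a dilation and an additive constant, $g_\infty$ is a limit along powers of two. By \eqref{eq:decay}, we may pass to the limit in $\lambda_n(t_0+1)$ term by term. This shows that the integral of $\partial_t^2g_\infty(x,t)\,w(t)$ vanishes, where $w\ge0$ is the cubic B-spline centered at $t_0+1$. The integral of $\partial_x^2g_\infty(x,t)\,w(t)$ vanishes too, since it reduces to boundary terms that tend to zero by \eqref{eq:holder}.

By Step~1, $\nabla^2g_\infty$ vanishes on a horizontal strip, and hence outside a disc. So the positive measure in \eqref{eq:lap} is zero for every $\eps$. Since $\nabla^2g_\infty$ is radial, the proposition follows.
\end{proof}

Let $\chi$ be the Laplacian of a smooth compactly supported function, rescaled by $n$. By Proposition~\ref{prop:plane} and \eqref{eq:two}, the norm of $f_\chi$ in the twisted Hilbert space tends to zero. So $f_\chi$ decouples from anything on the other side of a line. We now show that it also decouples from a boundary that surrounds it.

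\begin{proposition}\label{prop:domain}
Let $\chi$ be as above, and suppose that $4V$ lies in the bulk of a quad $\Omega$. Let the string of $f_\chi$ end on $L$, and fix the spins of $A$ and $B$ in both copies. Then the normalized weight of $f_\chi$ in $\Omega$ tends to zero as $n\to\infty$.
\end{proposition}

\begin{proof}
Rescale so that $V=[-1,1]^2$, and fix a small $\rho>0$. Shorten the top, right, left and bottom sides of $2V$ by $\rho$ at both ends. Let $D_1,\dots,D_4$ be their $\rho/10$-neighborhoods, in this order.

Let the string of $f_\chi$ run downwards along $x=2-3\rho/4$ until it leaves $3V$. In the plane, we end it in the square $[-1,1]\times[-6,-4]$. Let $\mathsf v$ be the indicator that both copies are vacant on this square, divided by its probability.

\head{Step 1: product observables in the plane.}
We claim that
\begin{equation}\label{eq:rs}
\langle f_\chi\,\mathsf v\,X_1X_2X_3X_4\rangle\to0
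\end{equation}
for any functions $X_j$ of the spins in $D_j$ with $|X_j|\le1$.

Move $X_1$ to the right by $x_1$. Then move $X_1X_2$ down by $x_2$, and finally move $X_3$ down by $x_3$. If all $x_j>10$, everything except $f_\chi$ lies below the line $t=-3/2$. The correlation then tends to zero by the Cauchy--Schwarz inequality. Here and below, the vectors involved have bounded norms, by Lemma~\ref{lem:abs} and mixing.

The three moves are translations along the lines $t=2-\rho/2$, $x=2-\rho/2$ and $x=-2+\rho/2$. Each line separates the moving factors from the others, with a gap of order $\rho$. By Lemma~\ref{lem:cone}, the correlation is holomorphic and uniformly bounded in the parameter of the move, in a strip of width $c\rho$. By Montel's theorem, convergence to zero extends to $x_3=0$, then to $x_2=0$, and then to $x_1=0$. This proves \eqref{eq:rs}.

\head{Step 2: comparison of $\Omega$ with the plane.}
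Let $\xi$ denote the spins on $\partial(2V)$. Let $w_\Omega(\xi)$ and $w_0(\xi)$ be the normalized weights of the exterior of $2V$, string included, in $\Omega$ and in the plane with $\mathsf v$ inserted. Both are positive. With $X=w_\Omega/w_0$, the weight we have to estimate is $\langle f_\chi\mathsf vX\rangle$.

The two models agree in $3V$. By mixing, $X$ varies by at most a bounded factor, and changing $\xi$ within distance $\rho$ of the corners multiplies it by $1+O(\rho^c)$.

Moreover, $X$ is bounded. To see this, replace $f_\chi$ by the normalized indicator that $V$ is vacant, with the same string. Its weight in $\Omega$ is at most $C$, by mixing. Its weight in the plane is at least $c$. Indeed, in each copy, the string has expectation at least the probability of a dual path between the two vacant squares.

Thus, up to a uniform error $O(\rho^c)$, $X$ is a bounded function $X'(\xi_1,\dots,\xi_4)$ of the spins on the four shortened sides. By Lemma~\ref{lem:abs}, the error contributes $O(\rho^c)$.

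\head{Step 3: approximation by products.}
Consider the positive measure obtained from the plane model with $f_\chi\mathsf v$ by replacing $Z^f$ with $Z^+$. It has bounded mass, and we normalize it. Let $\zeta_j$ be the spins on $\partial D_j$, and let $K_j$ be the conditional expectation from functions of $\xi_j$ to functions of $\zeta_j$. By the Markov property, we may replace $X'$ with $(K_1\otimes\dots\otimes K_4)X'$.

By mixing, $K_j$ has a density bounded by $C(\rho)$ with respect to the marginal laws. It is therefore Hilbert--Schmidt, and keeping its first $k$ singular values changes it by at most $C(\rho)/\sqrt k$ in operator norm. Each retained singular function of $\zeta_j$, multiplied by its singular value, is bounded by $C(\rho)$. Also, the joint law of the $\zeta_j$ has bounded density with respect to the product of their laws.

So, up to an $L^1$ error $C'(\rho)/\sqrt k$, our function is a sum of $k^4$ bounded products as in \eqref{eq:rs}. Let $n\to\infty$, then $k\to\infty$, and then $\rho\to0$.
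\end{proof}

\section{Identification of the limit via crossing probabilities}\label{sec:ident}

\noindent\emph{Proof of Theorem~\ref{thm:cross}.}
Pass to a subsequence along which the uniformizing maps, centered and divided by $n$, converge locally uniformly. Use a half-plane coordinate $w$ in which the common endpoint of $A$ and $L$ is $0$. For small $v>0$, add to $A$ a lattice approximation of the triangle
\[
T_v=\{|\mathrm{Re}\,w|+\mathrm{Im}\,w\le v\}.
\]
The enlarged arc meets $L$ at a point $p_v$, where the unwired region has angle $3\pi/4$. Let $\xx_v$ be the new crossing probability and $u_v$ the limit of the new cross-ratio.

By Griffiths' inequalities, $\xx_v$ increases with $v$. Along a further subsequence, it converges to an increasing function $\bar\xx(v)$. By mixing, $|\xx_v-\xx|\le Cv^c+o(1)$, and $u_v\to u$ as $v\to0$. So it suffices to prove that $\bar\xx(v)=F(u_v)$ at each point $v$ where $\bar\xx$ is differentiable. Fix such a $v$, and write $A$ for the enlarged arc and $\xx$ for $\xx_v$.

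\head{The observable.}
Superscripts will indicate the sources of $\nn_1$ and $\nn_2$. The measures $\PP^{\emptyset,\emptyset}$, $\xx\,\PP^{AB,\emptyset}$ and $\xx^2\,\PP^{AB,AB}$ are bounded multiples of restrictions of the measure with an additional edge $AB$. So our estimates apply to them. Let $\tau_A,\tau_B$ be the functions $\tau_\cC$ for the clusters of $A$ and $B$, and put
\[
H(z)=\EE^{\emptyset,\emptyset}[1-\tau_B(z)]+\xx^2\,\EE^{\emptyset,\emptyset}[1-\tau_A(z)]-2\xx^2\,\EE^{AB,\emptyset}[1-\tau_A(z)] .
\]
Averaging $h_\ell s_A$ over the labels gives $1-\tau_A$, and likewise for $B$. With $Y=\sigma_A\sigma_B$ and $Y'=\sigma_A'\sigma_B'$, we have $s_AYY'=s_B$. Proposition~\ref{prop:local} therefore gives, for $\chi$ of mean zero and small support,
\begin{equation}\label{eq:H}
H(\chi)=\big\langle f_\chi\,s_A\,(Y-\xx)(Y'-\xx)\big\rangle+o(1).
\end{equation}
The functions $H$ are uniformly bounded. By Proposition~\ref{prop:domain}, every weak limit $\bar H$ is harmonic.

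\head{Boundary values.}
Let $z$ be within a small distance $y$ of a boundary point $w_0$ that is not a junction. The errors below tend to zero as $n\to\infty$ and then $y\to0$.

If $w_0$ is on a free arc, the clusters of $A$ and $B$ stay away from it with high probability. So $\tau_A(z)=\tau_B(z)=1$, except near $L'$ under $\PP^{AB,\emptyset}$, where both equal $-1$.

Let $w_0\in A$. By \eqref{eq:count}, with high probability every cluster other than that of $A$ with $\tau_\cC(z)=-1$ lies within $\sqrt y$ of $w_0$. Then $\tau_A(z)$ is $\tau(z)$ times a function of the currents in this ball.

By Lemma~\ref{lem:ann}, the planar FK configuration of $\nn_2$ contains, with high probability, an open path from $A$ to $A$ around the ball. Adding this path to the odd set changes the sign of $\tau(z)$ and preserves the law of the currents in the ball. So $\tau_A(z)$ has mean $o(1)$ under each of our three measures.

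If $A$ and $B$ lie in different clusters, then $\tau_B(z)=1$ with high probability. The switching lemma now gives
\[
\EE^{\emptyset,\emptyset}[1-\tau_B(z)]=\xx^2\,\EE^{AB,AB}[1-\tau_A(z)]+o(1)=\xx^2+o(1).
\]
The case $w_0\in B$ is symmetric. Writing $\bar\xx=\bar\xx(v)$, we conclude that
\begin{equation}\label{eq:bv}
\bar H=0\ \text{ on }A\cup L,\qquad \bar H=-4\bar\xx^2\ \text{ on }L',\qquad\bar H=(1-\bar\xx^2)^2\ \text{ on }B .
\end{equation}

\head{Behavior at the junction.}
Let $\xi$ denote the spins of one copy within distance $r$ of $p_v$, and take $\sigma_A=+1$. We claim that
\begin{equation}\label{eq:lip}
|\EE[Y\mid\xi]-\xx|\le C(\xx_{v+Cr}-\xx_v).
\end{equation}
Let $\zeta$ be the spins in a concentric ball, larger by a constant factor. This ball lies in $T_{v+Cr}$. By monotonicity, $\xx_{v+Cr}-\EE[Y\mid\zeta]$ is nonnegative, and its mean is $\xx_{v+Cr}-\xx_v$. It depends only on the spins on the boundary of the larger ball. By mixing, conditioning on $\xi$ increases its mean by at most a constant factor. This proves \eqref{eq:lip}.

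Take $\chi$ to be a dipole at distance of order $r$ from $p_v$, such that the square $V$ and the string lie within distance $r$ of $p_v$. In \eqref{eq:H}, sum first over the spins outside this ball. The two copies are independent there, and each contributes a factor bounded by \eqref{eq:lip}. By Lemma~\ref{lem:abs} and the differentiability of $\bar\xx$ at $v$, we get $\bar H(\chi)=O(r^2)$. Thus $|\nabla\bar H|=O(r)$ at distance $r$ from $p_v$ along the bisector.

Now map the unwired region to the half-plane so that $A=(-\infty,0)$ and $B=(1-u_v,1)$. Then $p_v$ goes to infinity. In the new coordinate $z$, \eqref{eq:bv} and the Poisson formula give
\[
\bar H(z)=\frac1\pi\Big[(1-\bar\xx^2)^2u_v-4\bar\xx^2(1-u_v)\Big]\,\mathrm{Im}(-1/z)+O(|z|^{-2}).
\]
Since the angle at $p_v$ is $3\pi/4$, we have $|z|^{-1}\asymp r^{4/3}$. A nonzero bracket would make $|\nabla\bar H|$ of order $r^{1/3}$. So the bracket vanishes, which means that $2\bar\xx/(1+\bar\xx^2)=\sqrt{u_v}$. Equivalently, $\bar\xx=F(u_v)$. \hfill$\qed$

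\medbreak
\noindent\emph{Proof of Theorem~\ref{thm:sle}.}
By Theorem~\ref{thm:ks}, it suffices to identify the driving process $W_t$ of a subsequential limit. Map $\Omega$ to the half-plane so that the curve starts at $0$ and the free arc is $(0,\infty)$, reflecting if necessary. Let $g_t(z)=z+2t/z+\dots$ be the Loewner maps. Stop the curve when $\sqrt t+|W_t|$ reaches $R$. For all but countably many $R$, this stopping rule passes to the limit.

Take $y\gg R$ and a small $\rho$. Wire a lattice path $B$ that follows the semicircle of radius $\rho$ around $y$. In this modified model, the conditional probability that $B$ is connected to the original wired arc, given the first steps of the interface, is a martingale. By \eqref{eq:delete}, it is an average of crossing probabilities of the slit quad with some sites next to the free arc deleted. By Theorem~\ref{thm:cross}, it equals $F(u_t)+o(1)$ as $\delta\to0$, uniformly over the possible slits. Here
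\[
u_t=(1+O(\rho))\,\frac{4\rho\,g_t'(y)}{g_t(y)-W_t}.
\]
Wiring $B$ amounts to conditioning on its spins. By mixing, it changes the law of the stopped curve by a density $1+O(\rho^c)$. Also, $F(u)\sim\sqrt u/2$ as $u\to0$. Divide the martingale by its initial value, let $\delta\to0$, and then let $\rho\to0$. We find that
\[
\Big(\frac{y\,g_t'(y)}{g_t(y)-W_t}\Big)^{1/2}=1+\frac{W_t}{2y}+\frac{3W_t^2-16t}{8y^2}+O(y^{-3}),
\]
stopped as above, is a bounded martingale for all large $y$. The error term is uniform up to the stopping time. Hence $W_t$ and $W_t^2-\frac{16}3t$ are continuous local martingales. By L\'evy's characterization, $W_t$ is $\sqrt{16/3}$ times a standard Brownian motion. \hfill$\qed$

\end{document}
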